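\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A loop theorem for Lagrangian tori in symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract: }

A Lagrangian torus in a closed symplectic four-manifold is compressible if it bounds an embedded solid torus. We prove that this holds as soon as the torus is displaceable, or carries the boundary of a symplectic membrane of positive Maslov index and arbitrary genus. We deduce that null-homologous Lagrangian tori in $K3$ surfaces are smoothly unknotted.

\subsection{Results}

Throughout, $L$ denotes a Lagrangian torus in a closed connected symplectic four-manifold $(X,\omega)$. We call $L$ {\it compressible} if it bounds a smoothly embedded solid torus. Its smooth isotopy class then depends only on the free homotopy class of the core circle. In particular, if $X$ is simply connected, a compressible torus is {\it unknotted}, that is, smoothly isotopic to a product torus in a Darboux ball. A {\it membrane} is a compact connected embedded symplectic surface which meets $L$ exactly along its boundary, this boundary being a non-empty union of non-contractible circles of $L$.

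\begin{theorem}
\label{main}
Let $L$ be an incompressible Lagrangian torus in a closed symplectic four-manifold $(X,\omega)$. Then:
\begin{enumerate}
\item Every membrane has non-positive Maslov index.
\item For every $K>0$, there is a compatible almost complex structure on $X$ for which $L$ bounds no non-constant holomorphic disc of area at most $K$, and every non-constant holomorphic sphere of area at most $K$ covers an embedded $(-1)$-sphere disjoint from $L$.
\item If $\phi$ is a Hamiltonian diffeomorphism and $\phi(L)$ is transverse to $L$, then $\phi(L)\cap L$ contains at least four points.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor}
Every displaceable Lagrangian torus in a closed symplectic four-manifold is compressible. So is every Lagrangian torus in a rational or ruled symplectic four-manifold, minimal or not. $\square$
\end{corollary}

The second assertion follows from part 2, because such a manifold is covered by holomorphic spheres of bounded area, the bound being independent of the compatible structure \cite{McD1}.

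\begin{theorem}
\label{K3}
Suppose that $X$ is simply connected and $c_1(X)=0$, as for a $K3$ surface. Then a Lagrangian torus of $X$ is unknotted if and only if it is null-homologous.
\end{theorem}

Both theorems come from a statement on punctured curves, in the setting used by Welschinger \cite{W}. Identify $L$ with $\mathbb{R}^2/\mathbb{Z}^2$ and choose Weinstein coordinates $(q,p)$ near $L$, with $\omega=dp_1\wedge dq_1+dp_2\wedge dq_2$. An almost complex structure $J$ on $W=X\setminus L$ is {\it admissible} if it is tamed by $\omega$ and if, for some $\rho>0$, it satisfies $J\partial_{p_i}=|p|^{-1}\partial_{q_i}$ on $\{0<|p|\leq\rho\}$. Then $W$ has a negative cylindrical end over the unit cotangent bundle $(S^*L,\lambda)$ of the flat torus. The closed Reeb orbits are the lifts of the closed geodesics. They come in Morse-Bott circles, and $p$ has constant rational slope along them.

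A {\it curve} is a non-constant finite energy $J$-holomorphic map $u:(\Sigma,j)\to W$, where $\Sigma$ is a closed connected Riemann surface of genus $g$ with a finite, possibly empty, set of points removed. It defines a class in $H_2(X,L;\mathbb{Z})$. We write $\omega(u)$ for its area, $c(u)$ for half its Maslov index and $\chi(u)$ for the Euler characteristic of $\Sigma$. The integer $c(u)$ is the first Chern number when $u$ is closed. Every curve is a branched cover of a {\it simple}, that is somewhere injective, one.

\begin{theorem}
\label{loop}
Suppose that for some admissible $J$ there is a simple curve with $c\geq1$ which is not an embedded $(-1)$-sphere. Then $L$ is compressible.
\end{theorem}

The proof is a bend and break argument. A family of curves with $c\geq2$ which never degenerates must sweep out $W$, and yet it cannot approach $L$ from a direction of irrational slope. We apply this to the double of a smallest curve with $c\geq 1$, and conclude that this curve is an embedded plane or sphere.

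Let $\ell(u)$ be the total length of the asymptotic orbits of $u$. The {\it size} of $u$ is
$$e(u)=(\omega(u),-\ell(u))\in\mathbb{R}^2,$$
where the group $\mathbb{R}^2$ is ordered lexicographically. Sizes are positive, and both $e$ and $c$ are multiplied by the degree under coverings. By Stokes' formula, $\ell(u)\leq\omega(u)/\rho$ and no curve is contained in $\{|p|\leq\rho\}$. Moreover, $H^2(X,L;\mathbb{R})$ is spanned by closed forms vanishing near $L$, and these are bounded by multiples of $\omega$ on complex lines. Curves of bounded area thus have finitely many sizes, whatever their genus. Hence every non-empty set of curves has an element of least size.

We use three standard sets of facts.

\medskip
{\it Compactness.} Let $J_n\to J$ be admissible structures with the same $\rho$, and let $u_n$ be $J_n$-curves of bounded area and genus. By \cite{BEHWZ}, a subsequence converges to a holomorphic building. We call {\it limit curves} the non-constant components $v_1,\dots,v_k$ of its level in $W$. Their genus is at most that of $u_n$, and their images contain every point of $W$ which is a limit of points of the $u_n$. For large $n$,
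\begin{equation}
\label{limit}
\sum c(v_i)=c(u_n),\qquad \sum e(v_i)\leq e(u_n).
\end{equation}
Indeed, the relative homology class is preserved, and $\sum\ell(v_i)-\ell(u_n)$ is the $d\lambda$-energy of the lower levels. If equality holds in (\ref{limit}), all non-constant components of these levels cover trivial cylinders. In that case:
\begin{enumerate}
\item[(i)] the simple orbits underlying the ends of the $v_i$ are limits of those of the $u_n$;
\item[(ii)] no sequence of points of the $u_n$ tends to $L$ with $p$ of constant irrational slope;
\item[(iii)] $\sum\chi(v_i)\geq\chi(u_n)$, and the inequality is strict if $k\geq2$.
\end{enumerate}
For (iii), note that limit curves can only be joined through nodes or through lower components of negative Euler characteristic.

\medskip
{\it Linear theory.} The index of a curve is $2c-\chi$ when its asymptotic orbits are free to move, see \cite{DGI}. Fixing an orbit lowers the index by one and makes the Conley-Zehnder index of the puncture odd. With all orbits fixed, the index is thus $2(c+g-1)$. Let $D$ be the linearization of $F(u,j)=du+J\circ du\circ j$, with fixed orbits and variable $j$, in Sobolev spaces with small exponential weights. The following facts are in \S 3 of \cite{We}. The section $du$ is holomorphic for a natural holomorphic structure on $u^*TW$. It has a finite number $m$ of zeros, counted with multiplicities, and its image extends to a line subbundle $T$, with quotient $N$. The operator $D$ maps the variations with vanishing normal part onto the $T$-valued $(0,1)$-forms. Those which lie in its kernel form, modulo reparametrizations, a space of dimension $2m$. Finally, $D$ induces a Cauchy-Riemann type operator $D^N$ on $N$, of index $2(c+g-1-m)$.

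By Proposition 2.2 of \cite{We}, such an operator on a line bundle, with only odd punctures, is onto when its index exceeds $2g-2$. Allowing a simple pole or imposing a zero amounts to adding an odd puncture, and changes the index by $2$ or $-2$ respectively. Hence, when $n_+$ simple poles are allowed and $n_-$ zeros are imposed,
\begin{equation}
\label{auto}
D^N \mbox{ is onto if }\ c-m+n_+-n_-\geq1.
\end{equation}
In particular, an immersed curve with $c\geq1$ persists under small changes of $J$ and of its asymptotic orbits.

\medskip
{\it Genericity.} We say that a curve has {\it rational ends} if each of its asymptotic geodesics meets $\mathbb{Q}^2/\mathbb{Z}^2$. There are countably many such geodesics. For given $\rho$ and generic $J$, simple curves are regular, both with free ends and with fixed rational ends, and the non-immersed ones occur in codimension at least two. Also, curves of genus zero with $c=1$ and rational ends meet themselves and one another transversally. By (\ref{auto}), every simple curve with $c\geq1$ can then be deformed slightly to an immersed one with rational ends. This does not change $c$, $e$ or $\chi$.

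\medskip
We need one more generic property. In coordinates centered at a simple zero of $du$ and at its image, in which $J(0)$ is standard, we have $u(t)=\alpha t^2+\beta t^3+O(|t|^4)$ with $\alpha,\beta\in\mathbb{C}^2$. The point is an {\it ordinary cusp} if $\alpha$ and $\beta$ are independent over $\mathbb{C}$. Let $h$ be a smooth function defined near $u(x)$, where $x\in\Sigma$. We say that $(u,x)$ is {\it $h$-minimal} if $dh\neq0$ at $u(x)$ and $h(u'(x'))\geq h(u(x))$ for all nearby pointed curves $(u',x')$ with the same asymptotic orbits. Let $\mathcal{H}$ be the countable set of squared distances to rational points in the charts of a countable atlas of $W$.

\begin{lemma}
\label{cusps}
For generic $J$, the following holds. If $u$ is a simple curve with rational ends and $(u,x)$ is $h$-minimal for some $h\in\mathcal{H}$, then all critical points of $u$ are ordinary cusps.
\end{lemma}

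{\bf Proof:}

Fix $h$, the topological type and the class of the curve, its asymptotic orbits, and integers $m_1,\dots,m_n\geq1$ with sum $m$. There are countably many choices. Put $d=2(c+g-1)$. Let $\mathcal{S}$ be the space of tuples $(J,u,x_1,\dots,x_n,x)$ such that $u$ is a simple regular $J$-curve with these data, $du$ vanishes to order $m_i$ at $x_i$ and nowhere else, and $dh\neq0$ at $u(x)$. We also require either that $x=x_1$, or that $x$ be none of the $x_i$ and be a critical point of $h\circ u$. These two cases are treated separately, in the same way.

By the usual argument for evaluation maps (\S 3.4 of \cite{MS}, and \cite{Oh}, \cite{Sh} for jets), any finite jets at the marked points of local solutions of the linearized equation are realized by a tangent vector to the universal moduli space. It suffices for this to vary $J$ near one injective point outside $\{|p|\leq\rho\}$. Our conditions are thus cut out transversally. So $\mathcal{S}$ is a Banach manifold, whose projection to the space of structures $J$ is Fredholm of index $d+2n-4m$. When $m_i=1$, asking that $x_i$ not be an ordinary cusp is one more complex condition on the third jet, and lowers this index by two.

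Let $M$ be the $d$-dimensional moduli space of $J$-curves with fixed ends containing $u$. Since $h\circ u$ is critical at $x$, the formula $\varphi(\xi)=dh(\xi(x))$ defines a linear form on $T_uM$. We get a section $\varphi$ of a vector bundle of rank $d$ over $\mathcal{S}$, which vanishes when $(u,x)$ is $h$-minimal. We claim that its derivative has rank at least $d-2m$ at every zero.

At such a point, $D$ is onto and $\varphi$ vanishes on $\ker D$, so that $\varphi=\psi\circ D$ on the domain of $D$. The functional $\psi$ is non-zero because $dh\neq 0$. It is given by a section which solves the adjoint equation away from $x$, and which is therefore non-zero on a dense open set. Choose a small ball outside $\{|p|\leq\rho\}$ which meets $u$ in a single embedded disc, not containing $x$. Let $Y$ be a variation of $J$ supported in this ball and vanishing along the disc. It leaves $u$ holomorphic, and so defines a tangent vector to $\mathcal{S}$. It changes $D\xi$ by $(\nabla_\xi Y)\circ du\circ j$. The derivative of $\varphi$ in the direction $Y$ is then
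$$\xi\longmapsto-\psi\big((\nabla_\xi Y)\circ du\circ j\big).$$
The normal derivative of $Y$ is arbitrary. If this expression vanishes for all $Y$, the normal part of $\xi$ thus vanishes on the disc, and everywhere by unique continuation. Such vectors $\xi$ form a subspace of dimension $2m$ of $T_uM$, which proves the claim.

The zero set of $\varphi$ is therefore locally contained in a submanifold whose projection has index at most $(d+2n-4m)-(d-2m)=2(n-m)$. This is negative unless all $m_i$ equal one. In the latter case, the same argument applies to the stratum where some cusp is not ordinary, and gives an index at most $-2$. The Sard-Smale theorem concludes. $\square$

\begin{lemma}
\label{push}
Let $u$ be a curve, not necessarily simple or regular, such that $c(u)\geq2$ and all critical points of $u$ are ordinary cusps. Then no pair $(u,x)$ is $h$-minimal.
\end{lemma}

{\bf Proof:}

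Suppose that $(u,x)$ is $h$-minimal. If $x$ were a cusp, we would have $h(u(t))=h(u(0))+dh(\alpha t^2+\beta t^3)+O(|t|^4)$. Minimality would force $dh$ to vanish on $\mathbb{C}\alpha$, then on $\mathbb{C}\beta$, which is impossible. So $x$ is none of the cusps $x_1,\dots,x_m$, and $dh$ induces a non-zero linear form on $N_x$.

Let $H$ be the space of solutions of $D^N\nu=0$ with at most simple poles at the $x_i$. By the similarity principle, such a solution reads $r_i/t+o(|t|^{-1})$ near $x_i$. We call $r_i$ its residue. Since $c\geq2$, (\ref{auto}) shows that imposing $\nu(x)=0$, or $r_i=0$ for one index $i$, lowers the dimension of $H$ by two. We can thus choose $\nu\in H$ with $dh(\nu(x))<0$ and with all residues non-zero.

For $a\in\mathbb{C}^m$, let $w_a$ be the vector field equal to $(a_i/t)\partial_t$ near $x_i$, cut off inside fixed small discs which avoid $x$. The infinitesimal reparametrization $\xi_a$ of $(u,j)$ by $w_a$ extends smoothly over the $x_i$, since $du$ vanishes there. It belongs to $\ker D$. We work in an exponential chart centered at $(u,j)$ and put
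$$G(\epsilon,a,\zeta)=\epsilon^{-2}F(\epsilon\xi_a+\epsilon^2\zeta).$$
This map extends smoothly to $\epsilon=0$ by $G(0,a,\zeta)=D\zeta+Q(a)$, where $Q(a)$ is a smooth form with compact support.

Away from the $x_i$, the reparametrizations of $(u,j)$ by the flow of $w_a$ solve $F=0$. They read $\epsilon\xi_a+\epsilon^2\zeta_a+O(\epsilon^3)$ in the chart, so that $Q(a)=-D\zeta_a$ there. The normal part of $\zeta_a$ is $P(a)=\frac12(\nabla du)(w_a,w_a)^N$. Near $x_i$, we have $(\nabla du)(w_a,w_a)=(2\alpha+6\beta t)a_i^2/t^2+O(1)$, and $T$ is spanned by $2\alpha+3\beta t+O(|t|^2)$. Hence
$$P(a)=\frac{3a_i^2\beta^N}{2t}+O(1),\qquad \beta^N\neq0.$$
Away from the cusps, the normal part of $G(0,a,\zeta)$ equals $D^N(\zeta^N-P(a))$.

Choose $a$ so that $\nu+P(a)$ has no residue. Then all $a_i$ are non-zero. The section $\nu+P(a)$ is $o(|t|^{-1})$ and its image under $D^N$ is the smooth form $-Q(a)^N$, so it extends smoothly over the cusps. Since tangential forms are images of tangential variations, there is a $\zeta$ with $\zeta^N=\nu+P(a)$ and $G(0,a,\zeta)=0$.

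The derivative of $G(0,\cdot,\cdot)$ at $(a,\zeta)$ is onto. Indeed, its image is closed and contains the tangential forms. By (\ref{auto}), a smooth $N$-valued $(0,1)$-form with compact support away from the cusps can be written $D^N\nu'$, where $\nu'$ has at most simple poles. As the $a_i$ are non-zero, there is an $\dot a$ such that $\nu'+d_aP(\dot a)$ has no residue. This section is smooth as before, so the form lies in the image. Such forms are dense, whence the surjectivity.

The implicit function theorem now gives solutions $(a_\epsilon,\zeta_\epsilon)\to(a,\zeta)$ of $G(\epsilon,\cdot,\cdot)=0$, that is, curves $u_\epsilon\to u$ with the same asymptotic orbits. Since $\xi_{a_\epsilon}$ and $P(a)$ vanish at $x$,
$$h(u_\epsilon(x))=h(u(x))+\epsilon^2dh(\nu(x))+o(\epsilon^2).$$
This contradicts minimality. $\square$

\begin{lemma}
\label{sweep}
Let $J$ be generic. Let $\mathcal{F}$ be a set of curves with $c\geq2$ and rational ends, each of which is simple or is an unbranched cover of a simple curve. Suppose that $\mathcal{F}$ contains all sufficiently small deformations with fixed ends of its members. Let $Z$ be the union of their images and $O$ be a connected open subset of $W$. If $Z\cap O$ is non-empty and closed in $O$, then $O\subset Z$.
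\end{lemma}

{\bf Proof:}

Otherwise $Z$ has a boundary point in $O$. In a chart around it, choose a rational point outside $Z$ very close to this boundary point, and then a nearest point $u(x)$ of $Z$, with $u\in\mathcal{F}$. For the corresponding $h\in\mathcal{H}$, the pair $(u,x)$ is $h$-minimal. The same holds for the underlying simple pointed curve, since its deformations lift to deformations of $u$. By Lemma \ref{cusps}, the critical points of this simple curve are ordinary cusps. So are those of $u$, as the cover is unbranched. This contradicts Lemma \ref{push}. $\square$ \\

Suppose now that $J$ is generic and that some curve has $c\geq1$. Let $e_0=e_0(J)$ be the least size of such curves. A curve is {\it extremal} if $c\geq1$ and $e=e_0$.

\begin{lemma}
\label{bend}
Under these assumptions:
\begin{enumerate}
\item Every curve with $c\geq2$ has size at least $2e_0$. In particular, extremal curves have $c=1$ and are simple.
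\item Some extremal curve is a plane or a sphere.
\item No simple curve of genus zero has $c=2$ and size $2e_0$.
\end{enumerate}
\end{lemma}

{\bf Proof:}

In each case we argue by contradiction, starting from a simple curve $u$ with $c\geq 1$. We deform it to have rational ends, and let $\Gamma$ be the finite set of simple orbits underlying these ends. A curve has {\it ends on $\Gamma$} if all its asymptotic orbits cover elements of $\Gamma$.

1. Let $u$ have least size among the curves with $c\geq2$, and suppose that $e(u)<2e_0$. Multiple covers with $c>0$ have size at least $2e_0$, so $u$ is simple. Let $\mathcal{F}$ be the set of curves with $c\geq2$, size $e(u)$, genus at most that of $u$ and ends on $\Gamma$. They are all simple. A sequence in $\mathcal{F}$ cannot have two limit curves with $c\geq1$, by (\ref{limit}). So one limit curve has $c\geq2$. By the choice of $u$ it is the only one, and equality holds in (\ref{limit}). It belongs to $\mathcal{F}$ by (i). The set $Z$ is therefore closed, and by (ii) it is not the whole of $W$. This contradicts Lemma \ref{sweep}.

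We note a consequence. A convergent sequence of curves with $c=2$ and size $2e_0$ has as limit curves either a single curve with $c=2$ and size $2e_0$, or two extremal curves. In both cases, equality holds in (\ref{limit}).

2. Let $u$ be an extremal curve of largest Euler characteristic $\chi_0$, and suppose that $\chi_0\leq0$. Let $\mathcal{F}$ be the set of curves with $c=2$, size $2e_0$, $\chi\geq2\chi_0$ and ends on $\Gamma$. It is non-empty, because the domain of $u$ has a connected unbranched double cover. A non-simple member of $\mathcal{F}$ is a double cover of an extremal curve $v$. If it has $b$ branch points, then $2\chi_0\leq2\chi(v)-b\leq2\chi_0-b$, so that $b=0$. A sequence in $\mathcal{F}$ cannot have two extremal limit curves, since (iii) would give $\chi(v_1)+\chi(v_2)>2\chi_0$. Its only limit curve thus belongs to $\mathcal{F}$. Again $Z$ is closed and is not the whole of $W$, which contradicts Lemma \ref{sweep}.

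3. Let $u$ be such a curve. Let $\mathcal{F}$ be the set of simple curves of genus zero with $c=2$, size $2e_0$ and ends on $\Gamma$. Let $B$ be the union of the images of the extremal curves of genus zero with ends on $\Gamma$. It is closed by compactness. These extremal curves have index zero with fixed ends, so there are countably many of them, and $O=W\setminus B$ is connected. The curve $u$ meets each of them in a countable set, so that $Z\cap O$ is non-empty. A limit curve of a sequence in $\mathcal{F}$ either belongs to $\mathcal{F}$ or has its image in $B$, so $Z\cap O$ is closed in $O$. Lemma \ref{sweep} gives $Z\cup B=W$, which contradicts (ii). $\square$

\begin{lemma}
\label{disjoint}
Extremal spheres are embedded. Extremal planes are embedded and pairwise disjoint.
\end{lemma}

{\bf Proof:}

These curves have index zero and one respectively, so they are immersed. We use the gluing theorem of Chapter 10 of \cite{MS}: two regular holomorphic spheres, joined at a point where they are transverse, form a Gromov limit of holomorphic spheres.

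If an extremal sphere $u$ has a double point, glue two copies of $u$ there, using one branch on each copy. We get spheres with $c=2$ and size $2e_0$. By part 3 of Lemma \ref{bend}, they are double covers of extremal spheres. The latter converge to $u$, which is isolated, so they eventually equal $u$. The glued spheres then factor through $u$. This is impossible, since their necks pass from one branch to the other within a small ball.

Suppose that two distinct extremal planes meet. By positivity of intersections, they still meet after a small deformation making their ends rational, and then they meet transversally. Choose coordinates at an intersection point in which the two branches are the holomorphically parametrized coordinate axes. After a dilation, $J$ extends from the unit ball to a tamed structure on $\mathbb{C}P^2$ for which both axes are holomorphic lines. Gluing these lines gives smooth conics, and hence embedded $J$-holomorphic annuli in the ball which converge to the two branches. Fix on each branch an annulus around the origin which contains no other intersection or double point. Over it, the conics are graphs of normal sections tending smoothly to zero. We cut these sections off and continue along the planes. We obtain simple immersed cylinders $u_n$ with $c=2$ and size $2e_0$, which are holomorphic for structures $J_n\to J$. These structures are admissible for a fixed, possibly smaller, value of $\rho$.

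By (\ref{auto}), we may perturb $J_n$ to be generic. Parts 1 and 3 of Lemma \ref{bend}, applied to $J_n$ and $u_n$, give $e_0(J_n)<e_0$. By part 2, there are $J_n$-curves of genus zero with $c=1$ and size $e_0(J_n)$. By (\ref{limit}), one of their limit curves has $c\geq1$ and size less than $e_0$, a contradiction.

Finally, a double point of an extremal plane would be approximated by intersection points with the neighbouring planes of its one-dimensional moduli space. $\square$ \\

{\bf Proof of Theorem \ref{loop}:}

We argue by induction on $b_2(X)$. Let $C$ be the given curve. By \cite{McD2}, singular points of a simple curve, or of a union of such curves, can be turned into positive transverse double points by local perturbations of the curves and of $J$. We apply this to the finitely many critical points of $C$, decreasing $\rho$ if necessary. Then $C$ is immersed, and by (\ref{auto}) we may assume that $J$ is generic. The curve $C$ is still not an embedded $(-1)$-sphere, since by adjunction these are the simple spheres with $c=1$ and square $-1$. By Lemma \ref{bend}, there is an extremal sphere or plane.

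Suppose first that there is an extremal sphere $S$. It is an embedded $(-1)$-sphere in $W$, distinct from $C$. After a further local perturbation, $C$ meets $S$ transversally at distinct points. As in Lemma 2.3 of \cite{Go}, we arrange that $C$ coincides near $S$ with fibres of a standard tubular neighbourhood. We blow $S$ down \cite{McD1}. The resulting manifold $X'$ contains $L$, and $C$ becomes a simple curve $C'$ for an admissible structure, with $c(C')=c(C)+C\cdot S$. Either $c(C')\geq2$ or $C'=C$, so $C'$ is not an embedded $(-1)$-sphere. By induction, $L$ bounds a solid torus in $X'$. Since $X'\setminus L$ is connected, an isotopy fixing $L$ moves this solid torus off the ball which is blown up. Thus $L$ is compressible in $X$.

Suppose now that there is an extremal plane. By (\ref{limit}), a convergent sequence of extremal planes has a single limit curve, which is an extremal plane. A connected component of their moduli space is therefore a circle. With fixed end, $D^N$ is bijective by (\ref{auto}). The asymptotic orbit thus moves with non-zero speed along this circle. A non-zero tangent vector to the circle is hence a solution of $D^N\nu=0$ which tends to a non-zero constant at the puncture. Its zeros count positively and their number is $c-\chi=0$. Together with Lemma \ref{disjoint}, this shows that the planes form an injective immersion of $S^1\times\mathbb{C}$ in $W$.

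The ends of the planes converge exponentially to trivial cylinders, together with their derivatives along the family. For small $\delta$, the part of the image lying outside $\{|p|<\delta\}$ is thus an embedded solid torus $V$. Its boundary is contained in $L\times I$, where $I$ is a short arc of the circle $\{|p|=\delta\}$, and the projection $\partial V\to L$ is a covering. The sheets of this covering are ordered by their position in $I$. As $\partial V$ is connected, there is only one sheet. So $\partial V$ is a graph over $L$, and is isotopic to $L$. $\square$ \\

{\bf Proof of Theorem \ref{main}:}

1. The boundary circles of a membrane are disjoint and non-contractible, so we can choose the coordinates on $L$ to make $q_2$ constant on each of them. As the membrane is symplectic, $(q_1,p_1)$ are coordinates on it near such a circle. It is thus a graph $(q_2,p_2)=(\mbox{const},0)+f(q_1,p_1)$ over one side of $\{p_1=0\}$, with $f(q_1,0)=0$. Multiply $f$ by a cutoff function of $p_1/\delta$ which vanishes near zero. Where $|p_1|\leq\delta$, the derivative of the result in $p_1$ is bounded and its derivative in $q_1$ is $O(\delta)$. The surface hence remains symplectic for small $\delta$, and its ends are now trivial cylinders. Its interior is a simple punctured curve for some admissible $J$, so Theorem \ref{loop} gives $c\leq0$.

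2. Choose a compatible admissible $J$ for which all simple curves are regular. Simple planes and spheres then have $2c-\chi\geq0$, hence $c\geq1$. By Theorem \ref{loop}, there is no plane in $W$ and every sphere covers an embedded $(-1)$-sphere. Let $J_n$ be compatible structures on $X$ which stretch the neck around $L$ and equal $J$ outside $\{|p|\leq1/n\}$. A sequence of non-constant $J_n$-holomorphic discs or spheres of area at most $K$ has a subsequence converging to a building \cite{BEHWZ}. If this building had a puncture, an innermost breaking circle of the domain would cut off a plane. This plane would lie in $W$, since closed geodesics are not contractible in $L$. So there is no puncture. For large $n$, the curves then lie either in the Weinstein neighbourhood, which exactness forbids, or in a fixed compact subset of $W$. In the latter case they are $J$-holomorphic spheres. Hence $J_n$ has the required properties for large $n$.

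3. By Chekanov's theorem \cite{Ch}, $\phi(L)\cap L$ has at least $\dim H_*(L;\mathbb{Z}/2)=4$ points if, for some compatible structure, all non-constant discs and spheres have area greater than the Hofer norm of $\phi$. Take $K$ larger than this norm. When $X$ is minimal, part 2 provides such a structure. In general, the hypothesis on spheres only serves to exclude bubbling in moduli spaces of dimension at most one. Here the spheres of area at most $K$ have positive Chern number and miss $L$, and this remains true for nearby structures by Gromov compactness. Their bubbling would lower the dimension by at least two, and they cannot be attached to a constant strip. So it does not occur, and the theorem applies. $\square$ \\

{\bf Proof of Theorem \ref{K3}:}

An unknotted torus is null-homologous. Conversely, suppose that $[L]=0$. We construct a curve to which Theorem \ref{loop} applies.

Ho and Li \cite{HL} proved that for a null-homologous Lagrangian torus in a manifold of Kodaira dimension zero and positive Euler characteristic, the parallel tori $\{p=\mbox{const}\}$ are null-homologous in $W$. The boundary of a surface in the exterior of $L$ thus has no meridian component. Since $X$ is simply connected, it follows that every closed Reeb orbit bounds in this exterior.

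As $c_1(X)=0$, the Maslov index descends to a homomorphism $\mu:H_1(L;\mathbb{Z})\to2\mathbb{Z}$. It is non-zero, by a result of Smirnov \cite{Sm} which can be seen as follows. The manifold $X$ is spin and $L$ is characteristic, so the Rokhlin form of $L$ has Arf invariant $\sigma(X)/8=0$ modulo two \cite{FK}. Computed with a surface bounded by the Reeb orbit of a simple geodesic $\gamma$, this form takes the value $1+\mu(\gamma)/2$. If $\mu$ vanished, the Arf invariant would be one.

We can therefore choose the coordinates so that $\mu$ is positive on the oriented boundary of the half-cylinder $R=\{p_1>0,\ p_2=0,\ q_2=0\}$. Put $U_r=\{|p|<r\}$. We add to $\omega$ a small closed form vanishing near $L$ and rescale, so that $[\omega]/2\pi$ is integral in $H^2(X,L;\mathbb{R})$ and $U_5$ lies in the Weinstein neighbourhood. This changes neither $c_1$ nor $\mu$. There is now a Hermitian line bundle $\Lambda$ of curvature $-i\omega$, which is trivial over $U_5$ with connection $d-ip\,dq$. We equip $X$ with a compatible structure for which $p_1+iq_1$ and $p_2+iq_2$ are holomorphic on $U_5$. Since $R$ extends to a properly embedded oriented surface in $W$, there is also a complex line bundle $E$ over $W$ with a smooth section $\tau$ whose zero set in $U_5$ is $R$. We trivialize $E$ over the sector $\{|p_2|<p_1\}$, arrange that $\tau=1-e^{2\pi(p_2+iq_2)}$ there, and choose a connection which is trivial there.

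We recall Donaldson's perturbation theorem, in the form given by \cite{Do}, \cite{Au}. Multiply the metric by $k$. Sections of $\Lambda^k$ or $\Lambda^k\otimes E$ are {\it asymptotically holomorphic} if they are bounded in $C^2$ and their $\bar\partial$ is $O(k^{-1/2})$ in $C^1$. A section $s$ is {\it $\eta$-transverse} if $|\nabla s|>\eta$ wherever $|s|<\eta$. Where both properties hold, the zero set is a symplectic surface for large $k$. A {\it peak} at $y$ is an asymptotically holomorphic section, bounded below on the unit ball around $y$ and with Gaussian decay. Suppose we are given peaks, with uniform bounds, at all points of a compact set $Y$. Then for every $\delta>0$, an asymptotically holomorphic sequence can be made $\eta$-transverse on $Y$ for large $k$, with $\eta>0$ independent of $k$, by adding a combination of peaks at uniformly separated points of $Y$ with coefficients at most $\delta$.

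The peaks of $\Lambda^k$ can be chosen holomorphic on $U_3$. For $y\in U_4$, sum the holomorphic Gaussian of $\mathbb{C}^2$ over the lattice and cut it off in $U_5\setminus U_{9/2}$. For other $y$, take the usual peaks, which vanish on $U_3$. We apply the theorem with $Y=X$ to the holomorphic section $e^{-k|p|^2/2}$, cut off in the same way. We get sections $\sigma_k$ of $\Lambda^k$ which are $\eta$-transverse on $X$, are holomorphic on $U_3$ and satisfy $|\sigma_k|\geq1/2$ on $L$.

Next we apply the theorem with $Y=X\setminus U_2$ to the sections $\sigma_k\tau$, using the following peaks. Let $f_k$ be a cutoff function supported in $U_4\cap\{|p_2|<p_1/2,\ p_1>1/k\}$ and equal to one on $U_3\cap\{|p_2|\leq p_1/3,\ p_1\geq2/k\}$. We take it independent of $k$ outside $U_1$, with derivatives of polynomial growth in $k$, and view it as a section of $E$. If $y\in Y\cap U_3$ satisfies $|p_2|\leq p_1/4$, we multiply the peak of $\Lambda^k$ at $y$ by $f_k$. For the other $y\in Y$, we multiply it by a local unit section of $E$, cut off at a small fixed distance from $y$ so as to vanish on $U_{3/2}$ and on
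$$\Omega_k=U_{5/2}\cap\{|p_2|<p_1/5,\ p_1>2/k\}.$$
We obtain sections $s_k=\sigma_k\tau+r_k$ over $W$. Outside $U_1$, the term $r_k$ is asymptotically holomorphic and is $O(\delta)$ in $C^1$. On $U_{3/2}$, it is supported in the support of $f_k$ and is exponentially small in $C^1$. For $\delta$ small compared with $\eta$ and $k$ large, the zero set of $s_k$ is as follows.
\begin{itemize}
\item On $Y$, it is a symplectic surface.
\item On $\Omega_k$, it is a complex curve, because $s_k$ is holomorphic there and not identically zero.
\item On $\{|p|\leq3/k\}$, we have $|\sigma_k|\geq1/4$, so $s_k/\sigma_k$ is exponentially close to $\tau$. The zero set is $C^1$-close to $R$, and equals $R$ near $L$.
\item On the rest of $U_2$, the section $\tau$ does not vanish. Its norm is bounded below by a constant times $1/k$ on the support of $f_k$, and by a constant outside $U_{3/2}$. So $s_k/\tau=\sigma_k+r_k/\tau$ is asymptotically holomorphic and $\eta/2$-transverse, and the zero set is a symplectic surface.
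\end{itemize}
This zero set is thus symplectic, except at finitely many points near which it is a complex curve, and it equals $R$ near $L$. It is therefore holomorphic for some admissible $J$. The irreducible component containing the end of $R$ is a simple curve with one puncture and Maslov index $\mu(\partial R)>0$. By Theorem \ref{loop}, $L$ is compressible, hence unknotted. $\square$

\subsection{Remarks}

\begin{enumerate}
\item The knot problem for Lagrangian tori goes back to Luttinger \cite{Lu}. Filling a torus by holomorphic planes after stretching the neck is a program of Hofer and Luttinger, which Ivrii pursued for rational and ruled manifolds. Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} completed it in $\mathbb{R}^4$, $\mathbb{C}P^2$ and the monotone $S^2\times S^2$, where they even obtain Lagrangian isotopies. C\^ot\'e and Dimitroglou Rizell \cite{CD} studied links of tori in rational manifolds. The rational case of Corollary \ref{cor} belongs to these works, and the passage from a circle of planes to a solid torus is taken from \cite{DGI}. There, the planes are embedded because they are limits of the leaves of a foliation by spheres. A general four-manifold has no such foliation, and Lemmas \ref{bend} and \ref{disjoint} replace it.

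\item Welschinger \cite{W} used the constant direction of flat geodesics to prove that effective classes are orthogonal to Lagrangian tori. The same feature enters here through property (ii). The published version of \cite{W} also shows that a symplectic $(-1)$-sphere can be isotoped off a Lagrangian torus.

\item Bend and break is due to Mori, and McDuff \cite{McD3} proved that a positively immersed sphere with $c_1\geq2$ forces the existence of an embedded one. The use of cusps to rule out local extrema, in Lemmas \ref{cusps} and \ref{push}, adapts the saddle point property of Shevchishin \cite{Sh}. The double cover in Lemma \ref{bend} and the choice of a smallest curve recall the proofs of the loop theorem for three-manifolds by Papakyriakopoulos and by Meeks and Yau. The sections $\sigma_k$ are a variant of those of Auroux, Gayet and Mohsen \cite{AGM}.

\item For $K3$ surfaces with a K\"ahler form, Entov and Verbitsky \cite{EV}, extending work of Sheridan and Smith, proved that Lagrangian tori of vanishing Maslov class have non-zero primitive homology class. Theorem \ref{K3} determines the smooth isotopy class of all the null-homologous ones. It depends on gauge theory through \cite{HL}, whereas Theorems \ref{main} and \ref{loop} do not.

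\item Our isotopies are only smooth. We do not know whether a displaceable torus in a simply connected manifold is Lagrangian isotopic to a product torus. The inflation used in \cite{DGI} for this purpose requires closed curves which need not exist here.
\end{enumerate}

\subsection{Examples}

\begin{enumerate}
\item A torus with non-zero homology class is incompressible, so Theorem \ref{main} applies to it. This covers all non-zero generators of the space $A_\omega$ spanned by Lagrangian tori in \cite{W}.

\item Fintushel and Stern \cite{FS}, following Vidussi, constructed infinite families of null-homologous Lagrangian tori, pairwise not smoothly isotopic, in simply connected manifolds, some of which are homeomorphic to a $K3$ surface. At most one member of each family is compressible. All the others meet their transverse Hamiltonian images in at least four points. These examples also show that Theorem \ref{K3} fails without the hypothesis $c_1(X)=0$.

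\item Let $X$ be a four-torus with a linear symplectic form, or a product of two surfaces of positive genus with a product form. Then $L$ is compressible if and only if $\pi_1(L)\to\pi_1(X)$ is not injective. The condition is clearly necessary. If it holds, the image is generated by one element $\gamma$, since $\pi_1(X)$ has no torsion. This element lies in a group $\mathbb{R}^2$ of symplectomorphisms of the universal cover $\widetilde X$, acting properly with isotropic orbits: take a Lagrangian plane of translations, or a product of one-parameter groups of Euclidean or hyperbolic translations. The induced action on $\widetilde X/\langle\gamma\rangle$ is Hamiltonian and displaces a lift of $L$. By \cite{Ch}, applied in this geometrically bounded cover, $L$ bounds non-constant holomorphic discs of uniformly bounded area for all compatible structures. Part 2 of Theorem \ref{main} concludes.

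\item The Clifford torus of $\mathbb{C}P^2$ is compressible and is not displaceable, so the first assertion of Corollary \ref{cor} has no converse.
\end{enumerate}

\end{document}
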